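# Direct images of rank one local systems on hyperplane arrangements: an exact length formula and the failure of combinatorial invariance

Claude

*Autonomous unpublished manuscript*

**Abstract.** Budur and Liu gave a lower bound for the length of the direct image of a rank one local system on an arrangement complement, and conjectured that this length is combinatorial. We replace their bound by an exact formula, valid in all dimensions, and we disprove the conjecture. We also construct two arrangements of 16 hyperplanes in $\mathbb C^6$, defined over $\mathbb Q$, with isomorphic intersection lattices, different cohomology jump loci, and Milnor fibers with different Betti numbers.

## 1. Introduction

### 1.1. Notation

For $\lambda\in\mathbb C^*$ and a regular function $g$, let $K_\lambda(g)$ be the pullback to $\{g\ne0\}$ of the rank one local system on $\mathbb C^*$ with monodromy $\lambda$.

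Let $\mathcal A$ be an arrangement of distinct affine hyperplanes $H=\{f_H=0\}$ in $V=\mathbb C^n$, with complement $j:U\hookrightarrow V$. Every rank one local system on $U$ has the form $L=\bigotimes_H K_{t_H}(f_H)$. Write $\ell(\mathcal A,t)$ for the length of the perverse sheaf $Rj_*L[n]$.

An *edge* is a nonempty intersection of hyperplanes of $\mathcal A$, including $V$. For an edge $X$, put
$$U^X=X\setminus\bigcup_{H\not\supseteq X}H,\qquad L^X=\bigotimes_{H\not\supseteq X}K_{t_H}(f_H)\big|_{U^X},\qquad \mathrm{IC}_X=\mathrm{IC}(X,L^X).$$

Let $X\supseteq Y$ be edges. The hyperplanes containing $Y$ but not $X$ cut out a central essential arrangement in the vector space $X/Y$. Its complement $U_{X/Y}$ carries the local system $L_{X/Y}$, the tensor product of $K_{t_H}(f_H)$ over these hyperplanes. We call this pair the *minor* $X/Y$.

Two central pairs $(\mathcal A,t)$ and $(\mathcal A',t')$ are *equivalent* if some bijection of hyperplanes preserves the monodromies and induces an isomorphism of intersection lattices. An invariant is *combinatorial* if it agrees on equivalent pairs.

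### 1.2. Previous results

The main theorem of Budur and Liu [BL, Theorem 1.1] is the inequality
$$[Rj_*L[n]]\ \ge\ \sum_Y \dim H^{\operatorname{codim}Y}(U_{V/Y},L_{V/Y})\,[\mathrm{IC}_Y] \tag{1}$$
in the Grothendieck group of perverse sheaves. It can be strict for $n=3$. Equality was known in the following cases:

- $L$ is trivial (Looijenga, Budur–Saito, Oaku, Petersen, Bøgvad–Gonçalves; see [BL, Remark 1.2]);
- $n=2$, or $\mathcal A$ is generic [AB1, AB2];
- $n=3$ and all $t_H\neq1$ [BL].

The conditions $\ell=1$ [BLSW] and $\ell=2$ [BL] are combinatorial, and (1) is an equality in these cases too.

Budur and Liu asked whether every composition factor comes from a local system of rank one [BL, Question 3.6]. They conjectured that $\ell$ is combinatorial [BL, §1.3].

They also recorded two older conjectures [BL, §§1.4–1.5]. The first says that the cohomology jump loci are combinatorial. The second says that the dimensions of the monodromy eigenspaces $H^i(F)_\lambda$ of the Milnor fiber $F$ are combinatorial.

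The second conjecture holds for line arrangements with at most triple points [PS2]. Its analogue for *topological* line arrangements, in which the lines are embedded spheres, is false [Sg]. To my knowledge, all three conjectures were open for complex arrangements. For recent statements of the two older problems, see [Su, §1.4] and [MY, Problem 5.1(2)].

### 1.3. New results

Let $X\supsetneq Y$ be edges and put $d=\dim(X/Y)-1$. If the product of the monodromies of $L_{X/Y}$ is $1$, this local system descends to an open subset of $\mathbb P(X/Y)$, and we put
$$h^i(X/Y)=\dim IH^i(\mathbb P(X/Y),L_{X/Y}).$$
Otherwise we put $h^i(X/Y)=0$ for all $i$. Define
$$c(X/Y)=h^d(X/Y)-h^{d-1}(X/Y).$$

**Theorem A.** *For every arrangement and every rank one local system,*
$$[Rj_*L[n]]=[j_!L[n]]=\sum_Y m_Y[\mathrm{IC}_Y],\qquad m_Y=\sum_{V=X_0\supsetneq\dots\supsetneq X_k=Y}\ \prod_{i=1}^k c(X_{i-1}/X_i).$$
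*The last sum runs over chains of edges, and $m_V=1$. In particular $\ell=\sum_Ym_Y$, and every composition factor is the intersection complex of a rank one local system.*

Throughout, $\zeta=e^{2\pi i/7}$ and $\mu_7=\langle\zeta\rangle$.

**Theorem B.** *The Budur–Liu conjecture is false.*

1. *For every $n\ge14$, there are equivalent central essential pairs in $\mathbb C^n$, with monodromies in $\mu_7$, that have different lengths.*
2. *In some dimension there are such pairs with all monodromies equal to $\zeta$.*

Part 2 says that, for a reduced arrangement $\{f=0\}$, the intersection lattice does not determine the length of the $\mathscr D$-module $\mathcal O[1/f]f^{1/7}$. Together, Theorems A and B show that the numbers $h^i$ are not combinatorial.

**Theorem C.** *There are central essential arrangements $\mathcal A_+$ and $\mathcal A_-$ of 16 hyperplanes in $\mathbb C^6$, defined over $\mathbb Q$ and with isomorphic intersection lattices, whose Milnor fibers satisfy*
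$$\dim H^4(F_+)_{-1}=1,\qquad \dim H^4(F_-)_{-1}=0,$$
$$b_4(F_+)=b_4(F_-)+1,\qquad b_5(F_+)=b_5(F_-)+1.$$
*For the local system with all $t_H=-1$, the dimension of $H^4(U_\pm,L)$ is respectively $1$ and $0$. The dimension of $H^6(U_\pm,L)$ is respectively $41$ and $40$.*

Thus the two older conjectures are false as well, and the coefficients in (1) are not combinatorial.

These results do not decide the corresponding questions for $H^1$ or for $n=3$. The arrangements in Theorem C are explicit. For Theorem B(1), the proof shows that a counterexample occurs among the minors and generic sections of two explicit arrangements, but it does not identify which one.

### 1.4. Tools and credit

We use the standard theory of perverse sheaves. Hard Lefschetz for intersection cohomology with semisimple coefficients is due to Mochizuki [Mo].

Weights are used only for local systems of finite order and objects derived from them. These are direct summands of complexifications of mixed Hodge modules, so Saito's weight formalism applies [Sa].

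The inversion in Theorem A is of the kind familiar from Kazhdan–Lusztig theory. The line arrangements in §3 are of the type introduced by Guerville-Ballé and Viu-Sos [GV]. The sign that distinguishes them is the linking invariant of [AFG], read as the splitting of a double cover, as in [Sh]. Denham and Suciu [DSu] used a different matroid operation, parallel connection, to produce torsion in Milnor fiber homology. Detecting monodromy groups through tensor powers, as we do in §5, is Katz's method of moments.

## 2. The exact formula

Let $\mathcal I_X=\mathrm{IC}_X[-\dim X]$ and $A^i(X/Y)=IH^i(X/Y,L_{X/Y})$.

**Lemma 1.** *Let $X\supsetneq Y$ be edges and $d=\dim(X/Y)-1$. Then*
$$\mathcal H^i(\mathcal I_X)|_{U^Y}\cong L^Y\otimes A^i(X/Y).$$
*The space $A^i(X/Y)$ has dimension $h^i(X/Y)-h^{i-2}(X/Y)$ for $0\le i\le d$, and is zero otherwise. If $L$ has finite order, the isomorphism respects weights and $A^i(X/Y)$ is pure of weight $i$.*

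*Proof.* Let $X'=X\setminus\bigcup_{H\not\supseteq Y}H$, and let $\pi:X'\to X/Y$ be the projection. The local system $N=\bigotimes_{H\not\supseteq Y}K_{t_H}(f_H)$ is defined on all of $X'$, and
$$L^X=\pi^*L_{X/Y}\otimes N,\qquad N|_{U^Y}=L^Y. \tag{2}$$
Intermediate extension commutes, up to shift, with smooth pullback and with tensoring by $N$. By conicity, $A^i(X/Y)$ is the $i$-th stalk cohomology at the origin of the unshifted intersection complex on $X/Y$. This proves the first assertion.

By Deligne's construction, that stalk is $IH^i((X/Y)\setminus0,L_{X/Y})$ for $i\le d$, and is zero for $i>d$.

If the product of the monodromies is not $1$, the monodromy along the $\mathbb C^*$-orbits is nontrivial. The direct image to $\mathbb P(X/Y)$ then vanishes, and so do all these groups.

Otherwise, the Gysin sequence and hard Lefschetz identify the group in degree $i\le d$ with the cokernel of the injection
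$$IH^{i-2}(\mathbb P(X/Y),L_{X/Y})(-1)\longrightarrow IH^i(\mathbb P(X/Y),L_{X/Y}).$$
This gives both the dimension and the purity. ∎

*Proof of Theorem A.* Let $\Delta_Y$ be the extension by zero of $L^Y[\dim Y]$. The Grothendieck group of perverse sheaves equals that of constructible complexes. In this group, a complex is the alternating sum of its cohomology sheaves, restricted to the strata and extended by zero.

We have
$$\sum_{i=0}^d(-1)^i(h^i-h^{i-2})=(-1)^d(h^d-h^{d-1})$$
and $\dim X-\dim Y=d+1$. Lemma 1 therefore gives
$$[\Delta_X]=[\mathrm{IC}_X]+\sum_{Y\subsetneq X}c(X/Y)[\Delta_Y].$$
Iterating this identity proves the formula for $\Delta_V=j_!L[n]$.

By (2), $R^ij_*L|_{U^Y}=L^Y\otimes H^i(U_{V/Y},L_{V/Y})$. For $Y\ne V$, the space $U_{V/Y}$ is a $\mathbb C^*$-bundle, so its Euler characteristic is zero. Hence $[Rj_*L]=[j_!L]$.

The $\mathrm{IC}_Y$ are simple and pairwise non-isomorphic, so the $m_Y$ are the composition multiplicities. ∎

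For trivial $L$, we have $c(X/Y)=(-1)^d$. Theorem A then reduces to Hall's chain formula for the Möbius function, and recovers the known multiplicities $m_Y=|\mu(V,Y)|$.

## 3. Milnor fibers: proof of Theorem C

A *series extension* of a central arrangement replaces one defining form $g$ by the two forms $v$ and $g+v$, where $v$ is a new coordinate. Linear relations among the new forms correspond bijectively to relations among the old ones. Both new forms occur in a relation exactly when $g$ occurs in the corresponding old relation. So the new lattice depends only on the old lattice and the chosen hyperplane.

### 3.1. Thirteen lines

Let $I=\{0,2,3,4,5\}$ and
$$\Pi=\{(0,0),(4,4),(3,0),(5,2),(0,3),(2,5),(3,2),(5,4),(2,3),(4,5)\}.$$
Each element of $I$ occurs twice as a first coordinate and twice as a second coordinate. Each of $0,\pm1,\pm3$ occurs twice as a difference $i-j$.

Fix $\varepsilon=\pm1$. For $i\in I$ put $\alpha_i=\beta_i=4^i$, with the two exceptions
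$$\alpha_5=\varepsilon4^5,\qquad\beta_2=\varepsilon4^2.$$
Define
$$l_{ij}=\alpha_ix+\beta_jy+z,\qquad f_\varepsilon=\prod_{(i,j)\in\Pi}l_{ij}.$$
For $(i,j)\in\Pi$, the ratio $\alpha_i/\beta_j=\gamma_{i-j}$ depends only on $i-j$. Explicitly, $\gamma_1=4\varepsilon$, and $\gamma_k=4^k$ for $k=0,-1,\pm3$.

**Lemma 2.** *No three of the ten lines $l_{ij}=0$ in $\mathbb P^2$ are concurrent. They avoid the vertices of the triangle $xyz=0$, and they meet each side in pairs at five points. The lattice of these thirteen lines is independent of $\varepsilon$.*

*Proof.* All coefficients are nonzero, so the lines avoid the vertices. Two of them meet on $y=0$, $x=0$ or $z=0$ exactly when they share $i$, $j$ or $i-j$, respectively. No third line $l_{ij}$ passes through such a point.

It remains to consider three lines, no two of which share $i$, $j$ or $i-j$. Replace $4$ by a variable $s$. Their determinant is a sum of six monomials with coefficients $\pm1$. The exponents of the even and of the odd terms are, respectively,
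$$i_1+j_2,\ i_2+j_3,\ i_3+j_1\qquad\text{and}\qquad i_2+j_1,\ i_3+j_2,\ i_1+j_3.$$
An equality between an entry of the first list and an entry of the second would force two of the lines to share $i$, $j$ or $i-j$. So the two lists are disjoint.

Three signed monomials cannot sum to zero. Hence the determinant is a nonzero integer polynomial whose coefficients have absolute value at most $3$. By the rational root theorem, it does not vanish at $s=4$. ∎

Let $M=\mathbb P^2\setminus\{f_\varepsilon=0\}$ and $D=M\cap\{xyz=0\}$. Let $N$ be the rank one local system on $M$ with all monodromies $-1$. Put $\delta=1$ if $\varepsilon=1$, and $\delta=0$ if $\varepsilon=-1$.

**Lemma 3.** *The relative cohomology $H^k(M,D;N)$ has dimension $\delta$ for $k=1$ and $40+\delta$ for $k=2$. It is zero in all other degrees.*

*Proof.* The curve $D$ is connected. The local system $N|_D$ is trivial exactly when $f_\varepsilon$ has a continuous square root on the punctured cone over $D$. On the three coordinate planes, the square roots are, up to sign,
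$$g_x=\prod_{j\in I}(\beta_jy+z),\qquad g_y=\prod_{i\in I}(\alpha_ix+z),\qquad g_z=\Big(\prod_{j\in I}\beta_j\Big)\prod_k(\gamma_kx+y).$$
On the $z$-axis we have $g_x=g_y$, and on the $y$-axis we have $g_x=g_z$. On the $x$-axis,
$$\frac{g_z}{g_y}=\frac{\prod\beta_j\prod\gamma_k}{\prod\alpha_i}=\varepsilon.$$
Thus $\dim H^0(D,N)=\delta$. The curve $D$ is affine and $\chi(D)=3(2-5)-3=-12$. Hence $\dim H^1(D,N)=12+\delta$.

The boundary of $M$ has normal crossings, and all monodromies are nontrivial. So $H^*(M,N)=H^*_c(M,N)$. By Artin vanishing, this cohomology is concentrated in degree $2$, where its dimension is $\chi(M)=3-20+45=28$.

The long exact sequence of the pair $(M,D)$ completes the proof. ∎

### 3.2. Sixteen hyperplanes

Define $\mathcal A_\varepsilon$ in $\mathbb C^6$ by
$$Q_\varepsilon=x_1x_2y_1y_2z_1z_2\cdot f_\varepsilon(x_1+x_2,\ y_1+y_2,\ z_1+z_2).$$
It is obtained from $xyzf_\varepsilon$ by three series extensions. Its lattice is therefore independent of $\varepsilon$.

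For $\lambda^{16}=1$, let $L_\lambda=K_\lambda(Q_\varepsilon)$. With the usual convention for the monodromy,
$$H^*(F_\varepsilon)_\lambda=H^*(\mathbb PU_\varepsilon,L_\lambda),\qquad H^*(U_\varepsilon,L_\lambda)=H^*(F_\varepsilon)_\lambda\otimes H^*(\mathbb C^*). \tag{3}$$
For $\lambda=1$, these dimensions are combinatorial by the Orlik–Solomon theorem. Assume now that $\lambda\neq1$.

Let $\sigma:(\mathbb C^*)^2\to\mathbb C$ be the map $x=x_1+x_2$, and let $G=R\sigma_*K_\lambda(x_1x_2)$. The preimage of a disc centered at $0$ is homotopy equivalent to $(\mathbb C^*)^2$. Hence the stalk $G_0$ vanishes.

Over $x\ne0$, write $(x_1,x_2)=(xa,x(1-a))$. The local system becomes $K_{\lambda^2}(x)\otimes K_\lambda(a(1-a))$. The cohomology of the second factor on $\mathbb C\setminus\{0,1\}$ is one-dimensional and lies in degree $1$. So $G$ is the extension by zero of $K_{\lambda^2}(x)[-1]$.

The Künneth and projection formulas give
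$$H^k(U_\varepsilon,L_\lambda)=H^k\big(\mathbb C^3\setminus\{f_\varepsilon=0\},\ K_\lambda(f_\varepsilon)\otimes(G\boxtimes G\boxtimes G)\big). \tag{4}$$

**The eigenvalue $-1$.** Here $G^{\boxtimes3}[3]$ is the constant sheaf on $\{xyz\ne0\}$, extended by zero. Cancelling the factor $H^*(\mathbb C^*)$ on both sides of (4) gives
$$\dim H^k(F_\varepsilon)_{-1}=\dim H^{k-3}(M,D;N).$$
By Lemma 3, this equals $\delta$ for $k=4$, equals $40+\delta$ for $k=5$, and is zero otherwise.

**The eigenvalues $\lambda\neq\pm1$.** The extension by zero of $K_{\lambda^2}(x)$ now equals its derived direct image. Thus
$$\dim H^k(F_\varepsilon)_\lambda=\dim H^{k-3}(M\setminus D,N_\lambda),$$
where $N_\lambda$ has monodromy $\lambda$ around the ten lines and $\lambda^2$ around the three sides. We claim that $H^1(M\setminus D,N_\lambda)=0$.

We use the modular bound of [PS1, Theorem C]. Let $Z$ be a finite connected complex with torsion-free homology, let $\nu\in H^1(Z,\mathbb Z)$, and let $\lambda$ have order a power of a prime $p$. Then the Betti numbers of $Z$ twisted by $\lambda^\nu$ are at most those of the complex $(H^*(Z,\mathbb F_p),\nu\wedge)$.

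Apply this with $p=2$ to the complement of the thirteen planes in $\mathbb C^3$. In the Orlik–Solomon algebra modulo $2$, we have $\nu=\sum_{v\in\Pi}e_v$. Suppose $\nu\wedge\eta=0$ with $\eta=\sum\eta_He_H$. This equation splits into one equation for each intersection point.

A double point of $l_v$ and $l_w$ gives $\eta_v=\eta_w$. These double points define a 6-regular graph on ten vertices, which is connected. After subtracting a multiple of $\nu$, we may therefore assume that all $\eta_v=0$.

A triple point of $l_v$, $l_w$ and $x$ now gives
$$0=\eta_x(e_v+e_w)e_x=\eta_xe_ve_w.$$
So $\eta_x=0$, and likewise $\eta_y=\eta_z=0$. The twisted $H^1$ of the central complement therefore vanishes, and the claim follows.

Consequently $H^*(F_\varepsilon)_\lambda$ is concentrated in degree $5$. Its dimension is $\chi(M\setminus D)=40$ for both signs of $\varepsilon$.

Only the eigenvalue $-1$ depends on $\varepsilon$. Summing over $\lambda$ and using (3) proves Theorem C. ∎

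## 4. Lengths determine weight polynomials

Theorem C does not by itself imply Theorem B, since a jump in two adjacent degrees can cancel in the Grothendieck group. We need an additive invariant.

Let $\mathcal C_N$ be the class of central essential pairs of dimension at most $N$ with monodromies in $\mu_7$. For such a pair, define the *weight polynomial*
$$\Phi(\mathcal A,t)=\sum_{i,k}(-1)^i\dim\operatorname{Gr}^W_kH^i_c(U,L)\,q^k.$$

**Proposition 4.** *If $\ell$ is combinatorial on $\mathcal C_N$, then so are all the numbers $h^i$ and the polynomial $\Phi$.*

*Proof.* The class $\mathcal C_N$ is closed under taking minors and, in dimension at least $3$, under generic hyperplane sections. Both operations preserve equivalence. Each of the three steps below is an induction on $n=\dim V$.

*Step 1: $c$ is combinatorial.* By Theorem A, $\ell$ equals $c(V/0)$ plus a polynomial in the numbers $c(X/Y)$ of minors of smaller dimension. This polynomial depends only on the lattice.

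*Step 2: the $h^i$ are combinatorial.* We may assume $\prod t_H=1$. Put $d=n-1$ and $h^i=h^i(V/0)$. Stratifying $\mathbb PV$ and applying Lemma 1 gives
$$\sum_i(-1)^ih^i=\chi(\mathbb PU)+\sum_{0\neq Y\ne V}(-1)^{\operatorname{codim}Y-1}c(V/Y)\,\chi(\mathbb PU^Y).$$
This is combinatorial by Step 1.

For $i\le d-2$, weak Lefschetz identifies $h^i$ with the corresponding number for a generic hyperplane section. These $h^i$ are combinatorial by induction.

Hard Lefschetz gives $h^i=h^{2d-i}$, so
$$\sum_i(-1)^ih^i=2\sum_{i\le d-2}(-1)^ih^i+(-1)^d(h^d-2h^{d-1}).$$
Thus $h^d-2h^{d-1}$ is combinatorial. So is $h^d-h^{d-1}=c(V/0)$, and hence so are $h^d$ and $h^{d-1}$.

*Step 3: $\Phi$ is combinatorial.* Put
$$a_Y(q)=\sum_i(-1)^i\dim A^i(V/Y)\,q^i,$$
so that $a_V=1$. These polynomials are combinatorial by Lemma 1 and Step 2.

The dual of $L$ is its complex conjugate. By Poincaré duality and Lemma 1, the group $IH_c^{2n-i}(V,L)$ is pure of weight $2n-i$ and has dimension $\dim A^i(V/0)$.

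Compute the weight polynomial of $R\Gamma_c(V,\mathcal I_V)$ stratum by stratum, using the purity in Lemma 1. The result is
$$q^{2n}a_0(q^{-1})=\Phi(\mathcal A,t)+\sum_{Y\ne V}a_Y(q)\,\Phi(Y/0),$$
where $\Phi(0/0)=1$. Induction completes the proof. ∎

## 5. Equivalent pairs with different weight polynomials

We construct two families of arrangements with the same lattice but different symmetries of order seven. In each family, the symmetry splits the top weight part of the Gauss–Manin system into seven irreducible summands. The ranks of the summands differ between the two families, and a sixth fiber power detects the difference.

### 5.1. The arrangements

Fix $p\in\{2,3\}$. For $k\in\mathbb Z/7$ put
$$a_k(y)=\zeta^{(p-1)k}y-\zeta^{pk},\qquad f(y,z)=\prod_k\big(z-a_k(y)\big).$$
For $k\ne l$, the equation $a_k(y)=a_l(y)$ has the unique solution
$$s_{kl}=\frac{\zeta^{pk}-\zeta^{pl}}{\zeta^{(p-1)k}-\zeta^{(p-1)l}}.$$
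These numbers satisfy $s_{k+1,l+1}=\zeta s_{kl}$.

For both values of $p$, the numbers $|s_{01}|,|s_{02}|,|s_{03}|$ are, in some order,
$$2\cos(\pi/7),\qquad2\cos(2\pi/7),\qquad2\cos(3\pi/7).$$
Hence $S=\{s_{kl}\}$ consists of 21 distinct nonzero numbers, forming three $\mu_7$-orbits. Put $B=\mathbb C^*\setminus S$.

On $\mathbb C^{14}$ take coordinates $w,x,y_1,z_1,\dots,y_6,z_6$. Define $(\mathcal B_p,t)$ by the following 239 linear forms, where $1\le i\le6$, $k\in\mathbb Z/7$ and $s\in S$.

| Forms | Monodromy |
|---|---|
| $w,\ \ x,\ \ y_i,\ \ y_i-sw$ | $1$ |
| $x-sw$ | $\zeta^{-3}$ |
| $y_i-\zeta^kx$ | $\zeta$ |
| $z_i-\zeta^{(p-1)k}y_i+\zeta^{pk}w$ | $\zeta$ |

**Lemma 5.** *The pairs $(\mathcal B_2,t)$ and $(\mathcal B_3,t)$ are equivalent.*

*Proof.* Label the elements of $S$ by the pairs $\{k,l\}$. Start with the 23 pairwise non-proportional forms in $w,x$. Add the variables $y_1,z_1,y_2,\dots$ one at a time.

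At each step, the new forms have coefficient $1$ in the new variable. The difference of two new forms is proportional to an earlier form, whose label does not depend on $p$:

- for the $z_i$-forms indexed by $k$ and $l$, it is $y_i-s_{kl}w$;
- for $y_i-\zeta^rx$ and $y_i-s_{kl}w$, it is $x-s_{k-r,l-r}w$;
- in all other cases, it is $x$ or $w$.

Consider a set of forms containing at least one new form. Its rank is one more than the rank of its old forms together with the differences of its new forms. By induction, all ranks are independent of $p$. ∎

**Proposition 6.** *The polynomial $\Phi(\mathcal B_p,t)$ has degree $16$. Its leading coefficient is $4$ for $p=2$ and $3$ for $p=3$.*

The proof occupies the rest of this section.

### 5.2. Three cited results

A *reflection with eigenvalue $\lambda\neq1$* is a linear map conjugate to $\operatorname{diag}(\lambda,1,\dots,1)$.

**Middle convolution** ([K2, §§2.8–2.9, 3.3, 5.9]; see also [DSa, §1]). Let $E$ be an irreducible local system on $\mathbb C\setminus\Sigma$, with $\Sigma$ finite. Suppose its local monodromy $T_s$ is nontrivial for at least two points $s\in\Sigma$. For $\lambda\ne1$, let $MC_\lambda E$ be the local system on $\mathbb C\setminus\Sigma$ whose fiber at $v$ is
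$$IH^1\big(\mathbb P^1_u,\ E\otimes K_\lambda(u-v)\big).$$

- **(MC1)** $MC_\lambda E$ is irreducible, and $MC_{\lambda^{-1}}MC_\lambda E\cong E$.
- **(MC2)** At each $s\in\Sigma$, the local monodromy representation of $MC_\lambda E$ modulo its invariants is that of $E$ modulo its invariants, multiplied by $\lambda$.
- **(MC3)** If $T_\infty$ is the monodromy of $E$ along a large counterclockwise circle, then
$$\operatorname{rk}MC_\lambda E=\sum_{s\in\Sigma}\operatorname{rk}(T_s-1)-\dim\ker(\lambda T_\infty-1).$$

**Reflection criterion** ([BH, Proposition 6.4]; [K1, Theorem 1.4]). Suppose a connected algebraic subgroup of $SL(E)$ acts irreducibly on $E$ and is normalized by a reflection with eigenvalue different from $\pm1$. Then it equals $SL(E)$.

**Goursat–Kolchin–Ribet criterion** ([K1, Proposition 1.8.2]). Let $\mathcal V_r$ be finitely many local systems of ranks $n_r\ge3$ whose algebraic monodromy groups have identity components $SL_{n_r}$. Suppose that, for $r\ne r'$, no rank one twist of $\mathcal V_r$ is isomorphic to $\mathcal V_{r'}$ or to its dual. Then the identity component for $\bigoplus\mathcal V_r$ is $\prod SL_{n_r}$.

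### 5.3. A local system of rank five

On the configuration space of seven ordered points $b_k\in\mathbb C$, consider the local system with fiber
$$IH^1\Big(\mathbb P^1_z,\ K_\zeta\big(\textstyle\prod_k(z-b_k)\big)\Big).$$
When only one point moves, this is $MC_\zeta$ of a rank one system with six finite singularities. By (MC1)–(MC3), it is irreducible of rank $5$, and the meridians of the diagonals act by reflections with eigenvalue $\zeta^2$.

Let $P$ be its pullback to $B$ under $y\mapsto(a_k(y))_k$. This affine line meets the 21 diagonals at 21 distinct points. By Zariski's theorem, $\pi_1(\mathbb C\setminus S)$ surjects onto the fundamental group of the configuration space. Hence $P$ is irreducible. Its local monodromies at $S$ are reflections with eigenvalue $\zeta^2$.

The identity $a_{k+1}(\zeta y)=\zeta^pa_k(y)$ gives $f(\zeta y,\zeta^pz)=f(y,z)$. Therefore
$$f(y,y^p\xi)=\bar f(y^7,\xi)$$
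for a polynomial $\bar f$. Let $\bar B=\mathbb C^*\setminus\bar S$ be the image of $B$ under $u=y^7$, so that $|\bar S|=3$. Then $P$ is the pullback of the local system $\bar P$ on $\bar B$ with fiber
$$IH^1\big(\mathbb P^1_\xi,K_\zeta(\bar f(u,\xi))\big).$$
It follows that $\bar P$ is irreducible of rank $5$, with reflections of eigenvalue $\zeta^2$ at $\bar S$.

**Lemma 7.** *The eigenvalues of $T_0$ on $\bar P$ are the five elements of $\mu_7\setminus\{1,\zeta^p\}$. The eigenvalues of $T_\infty$ are the five elements of $\mu_7\setminus\{\zeta,\zeta^p\}$.*

*Proof.* All the polynomials $\prod_k(z-\alpha\zeta^{(p-1)k}y+\beta\zeta^{pk})$ have the same symmetry as $f$. Over a small circle, deform $(\alpha,\beta)$ linearly from $(1,1)$ to $(0,1)$. Over a large circle, deform it to $(1,0)$. The seven roots stay distinct, so the monodromy does not change. We may thus replace $\bar f$ by $u^p\xi^7\pm u^e$, with $e=0$ for $T_0$ and $e=1$ for $T_\infty$.

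Push forward along $\xi\mapsto\xi^7$ and substitute $\xi^7=u^{e-p}\theta$. The local system on the circle becomes
$$\bigoplus_{k\in\mathbb Z/7}K_{\zeta^{k(e-p)+e}}(u)\otimes IH^1\big(\mathbb P^1_\theta,\ K_{\zeta^k}(\theta)\otimes K_\zeta(\theta\pm1)\big).$$
The last factor vanishes for $k=0,-1$ and is one-dimensional otherwise. Since $e-p$ is invertible modulo $7$, each seventh root of unity occurs once, except $\zeta^e$ and $\zeta^p$. ∎

### 5.4. Seven summands

For $r\in\mathbb Z/7$ put
$$E_r=\bar P\otimes K_{\zeta^{-r}}(u),\qquad\bar{\mathcal V}_r=MC_\zeta E_r,\qquad n_r=\operatorname{rk}\bar{\mathcal V}_r.$$
Let $\mathcal V_r$ be the pullback of $\bar{\mathcal V}_r$ to $B$ under $x\mapsto x^7$.

Write $[\,\cdot\,]$ for the indicator of a condition. By Lemma 7, on $E_r$ we have
$$\operatorname{rk}(T_0-1)=4+[r\in\{0,p\}],\qquad\dim\ker(\zeta T_\infty-1)=1-[r\in\{2,p+1\}].$$
Each of the three points of $\bar S$ contributes $1$ to (MC3). Hence
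$$n_r=6+[r\in\{0,p\}]+[r\in\{2,p+1\}].$$
Explicitly,
$$(n_0,\dots,n_6)=\begin{cases}(7,6,8,7,6,6,6)&\text{if }p=2,\\(7,6,7,7,7,6,6)&\text{if }p=3.\end{cases}\tag{5}$$

By (MC2), the local monodromies of $\bar{\mathcal V}_r$ have the following properties.

**(a)** At each point of $\bar S$, the monodromy is a reflection with eigenvalue $\zeta^3$.

**(b)** All eigenvalues of $T_0$ lie in $\mu_7$. Its fixed space has dimension $2+[r\in\{2,p+1\}]\ge2$. Every other eigenspace has dimension at most $1$.

In particular, if $\eta\neq1$, then $\eta T_0$ on $\bar{\mathcal V}_r$ is not conjugate to $T_0$ on any $\bar{\mathcal V}_{r'}$.

**Lemma 8.** *The algebraic monodromy group of $\mathcal V=\bigoplus_r\mathcal V_r$ has identity component $\prod_rSL_{n_r}$. For every $r$,*
$$\det\mathcal V_r\cong\mathcal D:=K_{\zeta^3}\Big(\prod_{s\in S}(x-s)\Big).$$

*Proof.* By (b), the monodromy of $\mathcal V_r$ at $x=0$ is unipotent. Together with (a), this gives the determinant.

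Let $G$ be the algebraic monodromy group of $\bar{\mathcal V}_r$, acting on a fiber $E$. The action is irreducible by (MC1), and $\det G\subset\mu_7$. We first show that $G^0=SL(E)$.

Suppose $G$ permutes the summands of a decomposition $E=N_1\oplus\dots\oplus N_b$ with $b\ge2$. It does so transitively. A reflection $R$ of order $7$ preserves each summand, since a 7-cycle would force $\operatorname{rk}(R-1)\ge6$. The monodromy is generated by three such reflections and $T_0$, so $T_0$ permutes the summands cyclically. Then $T_0$ is conjugate to $e^{2\pi i/b}T_0$, contradicting (b). Thus $G$ is primitive.

By Clifford's theorem, every normal subgroup of $G$ acts isotypically. Write $E=E'\otimes E''$, where $G^0$ acts irreducibly on $E'$ and trivially on $E''$. By Schur's lemma, every element of $G$ is a tensor product of operators on the two factors. The eigenvalues $\zeta^3,1,\dots,1$ cannot be the entries of a rank one matrix with at least two rows and two columns. So one factor is one-dimensional, and $G^0$ is either scalar or irreducible.

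Suppose $G^0$ is scalar. Then $G$ is finite, and hence unitary. Take two reflections of order $7$ in $G$ with distinct root lines. They preserve the plane spanned by their roots and fix its orthogonal complement. A finite subgroup of $PGL_2(\mathbb C)$ containing an element of order $7$ is cyclic or dihedral. The two reflections therefore have the same eigenlines in that plane, and so they commute. Reflections with the same root line also commute. Thus the reflections of order $7$ generate a non-scalar abelian normal subgroup, which contradicts primitivity.

Hence $G^0$ is irreducible, and the reflection criterion gives $G^0=SL(E)$. Passing to the finite cover $B\to\bar B$ does not change the identity component.

It remains to check the Goursat–Kolchin–Ribet hypothesis. Suppose $\mathcal V_r\otimes\chi$ is isomorphic to $\mathcal V_{r'}$ or to its dual, with $\chi$ of rank one. Comparing eigenvalues at $S$ shows that $\chi$ has trivial monodromy there. It also excludes the dual, because $\zeta^3\ne\zeta^{-3}$. Unipotence at $0$ then shows that $\chi$ is trivial.

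So $\mathcal V_r\cong\mathcal V_{r'}$. By Frobenius reciprocity,
$$\bar{\mathcal V}_r\otimes K_\eta(u)\cong\bar{\mathcal V}_{r'}$$
for some $\eta\in\mu_7$. Property (b) forces $\eta=1$, and (MC1) gives $E_r\cong E_{r'}$. Taking determinants at $0$ yields $5r\equiv5r'\pmod 7$, so $r=r'$. ∎

### 5.5. Proof of Proposition 6

We use the following standard fact about weights. Let $C\subset\mathbb P^1$ be an affine open subset, and let $E$ be a mixed local system on $C$ of weights at most $k$. Suppose its monodromy at some puncture is a scalar different from $1$. Then $H^i_c(C,E)=0$ for $i\ne1$, the group $H^1_c(C,E)$ has weights at most $k+1$, and
$$\operatorname{Gr}^W_{k+1}H^1_c(C,E)=IH^1(\mathbb P^1,\operatorname{Gr}^W_kE). \tag{6}$$
Indeed, the scalar monodromy makes $H^1_c$ exact on subquotients of $E$. For $E$ pure of weight $k$, the kernel of the surjection $H^1_c\to IH^1$ comes from the local invariants, which have weights at most $k$. These identifications are natural in families.

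The product of all monodromies of $\mathcal B_p$ is $\zeta^{84-63}=1$. Hence $U=\mathbb C^*\times Z$, where $Z=U\cap\{w=1\}$, and $L$ is pulled back from $Z$.

The variety $Z$ is the sixfold fiber product, over $x\in B$, of
$$Y=\{(x,y,z):\ x,y\in B,\ y^7\ne x^7,\ f(y,z)\neq0\}.$$
The local system $L|_Z$ is the tensor product of $\mathcal D^{-1}$ and the six pullbacks of
$$\mathcal M=K_\zeta(f(y,z))\otimes K_\zeta(y^7-x^7).$$

The projection $\pi:Y\to B$ is a composite of two fiber bundles with punctured lines as fibers: first forget $z$, then forget $y$. Applying (6) twice shows that $R\pi_!\mathcal M=\widetilde{\mathcal V}[-2]$ for a mixed local system $\widetilde{\mathcal V}$ of weights at most $2$. Moreover,
$$(\operatorname{Gr}^W_2\widetilde{\mathcal V})_x=IH^1\big(\mathbb P^1_y,\ P\otimes K_\zeta(y^7-x^7)\big).$$
Pushing forward along $u=y^7$ turns the right side into
$$\bigoplus_rIH^1\big(\mathbb P^1_u,\ E_r\otimes K_\zeta(u-x^7)\big).$$
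Thus $\operatorname{Gr}^W_2\widetilde{\mathcal V}=\mathcal V$.

By the Künneth formula,
$$H_c^{12+i}(Z,L)=H^i_c\big(B,\widetilde{\mathcal V}^{\otimes6}\otimes\mathcal D^{-1}\big).$$
Only $i=1,2$ occur, and $H^{12+i}_c$ has weights at most $12+i$. So the weight polynomial of $(Z,L)$ has degree at most $14$. By right exactness of $H^2_c$, its coefficient of $q^{14}$ is
$$\dim H^2_c(B,\mathcal V^{\otimes6}\otimes\mathcal D^{-1}).$$
Since $\mathcal V$ has reductive monodromy, this is the multiplicity of $\mathcal D$ in $\mathcal V^{\otimes6}$.

The local system $\mathcal V^{\otimes6}$ is a sum of terms $\bigotimes_r\mathcal V_r^{\otimes k_r}$ with $\sum k_r=6$. By considering the center, such a term can have invariants under $\prod SL_{n_r}$ only if $n_r\mid k_r$ for every $r$. All $n_r$ are at least $6$, so the term must be $\mathcal V_r^{\otimes6}$ with $n_r=6$. Each such term occurs once, and its invariants form the line $\bigwedge^6\mathcal V_r\cong\mathcal D$.

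By Lemma 8, the multiplicity of $\mathcal D$ is therefore $\#\{r:n_r=6\}$. By (5), this is $4$ for $p=2$ and $3$ for $p=3$. The factor $\mathbb C^*$ multiplies the weight polynomial by $q^2-1$. ∎

## 6. Proof of Theorem B

### Part 1

Lemma 5 and Proposition 6 show that $\Phi$ is not combinatorial on $\mathcal C_{14}$. By Proposition 4, neither is $\ell$.

To raise the dimension, add a new coordinate, together with its zero hyperplane with monodromy $\zeta$. This replaces $Rj_*L[n]$ by its external product with a simple perverse sheaf, and so preserves the length. Part 1 follows. ∎

### Part 2

For a central essential pair, let $m(\mathcal A,t)$ be the multiplicity of the skyscraper sheaf $\mathbb C_0$ in $j_!L[n]$. By Theorem A,
$$\ell(\mathcal A,t)=\sum_Ym(V/Y). \tag{7}$$

**Lemma 9.** *Suppose $t_H=ab$, where $a$, $b$ and $ab$ are all different from $1$. Make a series extension at $g=f_H$, giving $v$ monodromy $a$ and $g+v$ monodromy $b$. Then $m$ is unchanged.*

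*Proof.* In this proof, every $K_\lambda(\cdot)$ is extended by zero. Let $\mathcal P$ be the perverse sheaf $j_!L[n]$ for the pair with $H$ deleted. We must compare the multiplicities of the skyscraper at the origin in
$$\mathcal P\otimes K_{ab}(g)\qquad\text{and}\qquad(\mathcal P\boxtimes K_a(v)[1])\otimes K_b(g+v).$$
Both expressions are exact functors of $\mathcal P$. We may therefore replace $\mathcal P$ by a simple perverse sheaf $\mathcal S$.

For $\lambda\ne1$, consider the surjection from $\mathcal S\otimes K_\lambda(g)$ onto the intermediate extension of its restriction to $\{g\neq0\}$. The target has no composition factor supported in $\{g=0\}$. The kernel is $\ker(\lambda T-1)$ on the perverse nearby cycles ${}^p\psi_g\mathcal S$, where $T$ is the monodromy [Be]. Since $\lambda\ne1$, we may use the vanishing cycles ${}^p\phi_g\mathcal S$ instead. Thus the first multiplicity is that of $\mathbb C_0$ in
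$$\ker\big(abT-1\mid{}^p\phi_g\mathcal S\big).$$

The perverse sheaf $\mathcal S\boxtimes K_a(v)[1]$ is also simple. So the second multiplicity is that of $\mathbb C_0$ in
$$\ker\big(bT-1\mid{}^p\phi_{g+v}(\mathcal S\boxtimes K_a(v)[1])\big).$$
These vanishing cycles are supported in $\{g=v=0\}$, because the sheaf is locally constant in the $v$-direction wherever $v\ne0$.

The Thom–Sebastiani theorem [Ma] identifies them there with ${}^p\phi_g\mathcal S\boxtimes{}^p\phi_v(K_a(v)[1])$, with the tensor product of the monodromies. The second factor is one-dimensional, with monodromy $a$. Hence the two kernels are isomorphic. ∎

Suppose now that $\ell$ were combinatorial, in all dimensions, for pairs with all $t_H=\zeta$. By (7) and induction on the dimension, $m$ would be combinatorial for these pairs.

By Lemma 9, a hyperplane with monodromy $\zeta^k$, where $2\le k\le6$, can be replaced by two hyperplanes with monodromies $\zeta$ and $\zeta^{k-1}$ without changing $m$. This operation preserves equivalence. Repeating it shows that $m$ would be combinatorial whenever all $t_H\in\mu_7\setminus\{1\}$. By (7), so would $\ell$.

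Finally, suppose $t_H=1$ for some $H$. Let $j'$ and $L'$ belong to the pair with $H$ deleted. There is an exact sequence of perverse sheaves
$$0\to\Delta_H\to j_!L[n]\to j'_!L'[n]\to0.$$
Thus $\ell$ is the sum of the lengths for the restriction to $H$ and for the deletion of $H$. Both have fewer hyperplanes, and passing to the essentialization does not change the length.

By induction on the number of hyperplanes, $\ell$ would be combinatorial for all monodromies in $\mu_7$. This contradicts Part 1. ∎

## References

[AB1] T. Abebaw, R. Bøgvad, *Decomposition of D-modules over a hyperplane arrangement in the plane*, Ark. Mat. 48 (2010).

[AB2] T. Abebaw, R. Bøgvad, *Decomposition factors of D-modules on hyperplane configurations in general position*, Proc. Amer. Math. Soc. 140 (2012).

[AFG] E. Artal Bartolo, V. Florens, B. Guerville-Ballé, *A topological invariant of line arrangements*, Ann. Sc. Norm. Super. Pisa 17 (2017).

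[Be] A. Beilinson, *How to glue perverse sheaves*, Lecture Notes in Math. 1289 (1987).

[BH] F. Beukers, G. Heckman, *Monodromy for the hypergeometric function ${}_nF_{n-1}$*, Invent. Math. 95 (1989).

[BL] N. Budur, Y. Liu, *Length of perverse sheaves on hyperplane arrangements*, arXiv:1903.01924.

[BLSW] N. Budur, Y. Liu, L. Saumell, B. Wang, *Cohomology support loci of local systems*, Michigan Math. J. 66 (2017).

[DSa] M. Dettweiler, C. Sabbah, *Hodge theory of the middle convolution*, Publ. RIMS 49 (2013).

[DSu] G. Denham, A. Suciu, *Multinets, parallel connections, and Milnor fibrations of arrangements*, Proc. London Math. Soc. 108 (2014).

[GV] B. Guerville-Ballé, J. Viu-Sos, *Configurations of points and topology of real line arrangements*, arXiv:1702.00922.

[K1] N. Katz, *Exponential Sums and Differential Equations*, Ann. of Math. Studies 124 (1990).

[K2] N. Katz, *Rigid Local Systems*, Ann. of Math. Studies 139 (1996).

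[Ma] D. Massey, *The Sebastiani–Thom isomorphism in the derived category*, Compositio Math. 125 (2001).

[Mo] T. Mochizuki, *Asymptotic behaviour of tame harmonic bundles and an application to pure twistor D-modules*, Mem. Amer. Math. Soc. 185 (2007).

[MY] P. Mücksch, M. Yoshinaga, *Milnor fibrations and oriented matroids*, arXiv:2508.15331.

[PS1] Ş. Papadima, A. Suciu, *The spectral sequence of an equivariant chain complex and homology with local coefficients*, Trans. Amer. Math. Soc. 362 (2010).

[PS2] Ş. Papadima, A. Suciu, *The Milnor fibration of a hyperplane arrangement: from modular resonance to algebraic monodromy*, Proc. London Math. Soc. 114 (2017).

[Sa] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).

[Sg] S. Sugawara, *Alexander modules and Milnor fibers of topological line arrangements*, arXiv:2611.32339.

[Sh] T. Shirane, *Connected numbers and the embedded topology of plane curves*, Canad. Math. Bull. 61 (2018).

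[Su] A. Suciu, *Profinite completions and cohomology jump loci*, arXiv:2609.38675.
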